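\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathbf e}
\newcommand{\E}{\mathbf E}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\diag}{diag}

\title{Space-Time Mixing SRB Measures\\ for Homogeneous Reaction-Diffusion Systems}
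\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bunimovich and Sinai defined space-time chaos by the property that the natural invariant measure is mixing in both space and time, and they established it for coupled map lattices. We prove that it occurs for a partial differential equation. In every dimension $d\ge1$ we construct an autonomous, spatially homogeneous system $\partial_tu=\Delta u+f(u)$ on $\R^d$ with an SRB measure that is mixing under the full group $\R^{1+d}$ of translations. The measure has absolutely continuous spectrum and positive entropy per unit space-time volume. It describes the time averages of typical solutions starting in an open set of bounded data. The proof combines a stable family of disordered patterns, maintained by fast reactions, with a Lyapunov--Perron reduction to a spin system at high temperature.
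\end{abstract}

\tableofcontents

\section{Introduction}

Dissipative systems in large domains are often disordered in space as well as in time. Bunimovich and Sinai \cite{BS} proposed a mathematical definition of this behaviour: the natural, or Sinai--Ruelle--Bowen (SRB), measure should be mixing under the time evolution and under spatial translations. They verified it for lattices of weakly coupled expanding maps, whose theory is now well developed, see e.g.\ \cite{PS,BK,JP,KL}. Such lattices serve as simplified models of partial differential equations. Whether an autonomous, homogeneous PDE can itself have this property has, to our knowledge, remained open.

\medskip
For PDEs there are two lines of results. The first follows the program of Eckmann and Ruelle \cite{ER} and develops SRB measures in Hilbert and Banach spaces \cite{LLL,BY}. It requires finitely many unstable directions, as in a bounded domain. The second concerns unbounded domains and the topological entropy per unit volume \cite{CE}. Mielke and Zelik embedded space-time Bernoulli shifts in reaction-diffusion systems \cite{MZ1} and in the Swift--Hohenberg equation \cite{MZ2}, using an explicit modulation of the equation in $t$ and $x$. The closest result to ours is due to Turaev and Zelik \cite{TZ}, who removed the modulation and proved positive space-time topological entropy for a one-dimensional Ginzburg--Landau equation. Their solutions are selected so that a grid of chaotic solitons does not drift, and they expect most such grids to break up. These works give large sets of chaotic solutions, but do not describe the statistics of typical ones.

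\medskip
We consider systems with equal diffusion coefficients,
\begin{equation}\label{rd}
\partial_tu=\Delta u+f(u),\qquad x\in\R^d,\quad u\in\R^N .
\end{equation}
The difficulty comes from the continuous symmetries. To imitate a coupled map lattice one needs a pattern that marks cells and time steps. A periodic pattern cannot be used, because its phase is an eigenfunction of the translations and rules out mixing. The pattern must therefore have unbounded phase fluctuations. It must also be stable under bounded perturbations, although long-wave modulations of its phases are never damped at a uniform rate.

\medskip
Our system has two parts. The first, called the \emph{carrier}, has a family of exact solutions whose cells are positioned by $d+1$ independent random walks. Translations act on this family in a mixing way. Fast reactions force some components to follow the gradients of the phases. As a result, the deformation of the pattern solves the heat equation up to an error that is integrable in time, and this gives nonlinear stability. The second part consists of two complex fields that pass a phase back and forth in every cell and double it each time. We reduce their dynamics exactly to a weakly coupled lattice of doubling maps with memory.

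\medskip
Several ideas come from elsewhere. The translation action on the carrier is a symbolic version of the time changes of product flows introduced by Vinhage \cite{Vin}. Phase doubling between two alternately excited oscillators is due to Kuznetsov \cite{Kuz}. Derivatives were made into new unknowns by Kwak \cite{Kwak}, and fast reactions were used to emulate differential terms in \cite{IMN}. As in the slow manifold construction of \cite{DKSTT}, we absorb small cross-diffusion terms into the decay of a linear fast reaction. The representation of an SRB measure as a Gibbs state follows \cite{BS,BK}. Apart from standard facts of parabolic and ergodic theory, the only result we quote is Dobrushin's comparison theorem.

\medskip
\textbf{Organization of the paper.} Section \ref{s2} states the results and defines the system. Section \ref{s3} treats the carrier, and Section \ref{s4} the chaotic fields. The main theorems are proved in Section \ref{s5}. Two longer proofs are postponed to Section \ref{s6}.

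\section{Problem Setting and Main Results}\label{s2}

\subsection{Space-Time Chaos for PDE}

We write $z=(t,x)\in\R^{1+d}$, denote the standard basis by $e_0,\dots,e_d$, and use the maximum norm on $\R^{1+d}$ and $\Z^{1+d}$. We call $f\in C^\infty(\R^N;\R^N)$ \emph{dissipative} if its derivatives of each order $\ge1$ are bounded and $f(u)\cdot u\le C-\frac12u\cdot u$. Then \eqref{rd} is globally well posed for bounded data. The set $\cX$ of bounded solutions defined on all of $\R^{1+d}$ is compact for locally uniform convergence, and $\R^{1+d}$ acts on it by $T_zu=u(z+\cdot)$.

A \emph{local observable} is a bounded real functional with
$|\Phi(u)-\Phi(u')|\le C\sup_{|z|\le r}|u(z)-u'(z)|$ for some $C,r$. We put $\Phi_z=\Phi\circ T_z$.

\begin{definition}\label{def:srb}
An unstable plaque is a family $u^\tau\in\cX$, $\tau\in\ell^\infty(\Z^d)$, such that for some $c,C>0$:
\begin{enumerate}[label=\textup{(P\arabic*)}]
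\item $\|u^\tau(t)-u^{\tau'}(t)\|_\infty\le Ce^{ct}\|\tau-\tau'\|_\infty$ for $t\le0$;
\item $\sup_n\operatorname{dist}(\tau_n-\tau'_n,\Z)\le C\sup_{t\le0}\|u^\tau(t)-u^{\tau'}(t)\|_\infty$;
\item if $u\in\cX$ and $\|u(t)-u^\tau(t)\|_\infty$ is at most $c$ for $t\le0$ and tends to $0$ as $t\to-\infty$, then $u$ belongs to the family.
\end{enumerate}
An invariant probability measure on $\cX$ is an SRB measure if it is a mixture of laws of the following kind: the law of $u^\tau$ for a fixed plaque and a random $\tau\in[0,1]^{\Z^d}$, where the conditional law of any finitely many $\tau_n$ given the others is equivalent to Lebesgue measure.
\end{definition}

This is absolute continuity along unstable manifolds, in the form appropriate when these have infinite dimension.

\begin{theorem}\label{thm1}
For every $d\ge1$ there are $N$, a dissipative $f$, and a $T$-invariant probability measure $\mu$ on $\cX$ with the following properties.
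\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu$ is an SRB measure.
\item Every function of mean zero in $L^2(\mu)$ has an absolutely continuous spectral measure on $\R^{1+d}$. In particular,
\[
\mu(A\cap T_zA')\to\mu(A)\mu(A')\quad\text{as }|z|\to\infty
\]
for all Borel sets $A,A'\subset\cX$.
\item $\mu$ has positive entropy per unit space-time volume, that is, a lattice of translations of rank $1+d$ acts with positive entropy.
\end{enumerate}
\end{theorem}

The second result says that $\mu$ is observed. Let $\mathbb T=\R/\Z$. A random $\vartheta\in\mathbb T^{\Z^d}$ has a \emph{regular law} if its coordinates are independent with densities $e^{-\mathcal V_n}$, where $\sup_n\|\mathcal V_n'\|_\infty<\infty$. This includes the uniform law, as well as arbitrarily concentrated ones.

\begin{theorem}\label{thm2}
For the system of Theorem \ref{thm1} there are $\delta>0$, a probability space $(\Omega,\nu)$, and bounded continuous initial data
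\[
\Gamma_m(\vartheta)=\Gamma^*_m+\sum_{n\in\Z^d}\Gamma_{m,n}(\vartheta_n),\qquad m\in\Omega,\quad\vartheta\in\mathbb T^{\Z^d},
\]
where each $\Gamma_{m,n}$ is a smooth closed curve of exponentially localized functions, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $\nu$-a.e.\ $m$ the following holds for every continuous $v$ with $\|v\|_\infty<\delta$, every regular law of $\vartheta$ and every local observable $\Phi$. Almost surely, the solution with $u(0)=\Gamma_m(\vartheta)+v$ satisfies
\[
\lim_{T\to\infty}\frac1T\int_r^T\Phi_{(t,0)}(u)\,dt=\int\Phi\,d\mu .
\]
\item Let $m$ have a law that is absolutely continuous with respect to $\nu$, and let $\vartheta$ be independent of $m$ with a regular law. If $u(0)=\Gamma_m(\vartheta)$, then $\E\,\Phi_{(t,0)}(u)\to\int\Phi\,d\mu$ as $t\to\infty$, for every local observable $\Phi$.
\end{enumerate}
\end{theorem}

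For fixed $m$ the data $\Gamma_m(\vartheta)+v$ form an open subset of $C_b(\R^d;\R^N)$. By (i), the basin of $\mu$ fills this set up to a null set on each torus $v=\mathrm{const}$.

\begin{remark}
The nonlinearity is constructed for the purpose, and we do not claim that the results survive a perturbation of $f$. The carrier preserves the steps of its random walks, so they play the role of conserved quantities, and $m$ records them. The absence of long-range order comes from these steps, while the entropy is produced by the dynamics. Accordingly, we do not claim that $\mu$ is the only SRB measure on $\cX$. We give no rate of mixing.
\end{remark}

\subsection{Construction of the System}

We work with $\cL=\partial_t-\eps\Delta$ for a small $\eps>0$, so that the reactions are fast compared with diffusion. Rescaling $x$ gives \eqref{rd}. The fundamental solution of $\cL+\lambda$ is
\[
\cG_\lambda(z)=\mathbf 1_{t>0}\,(4\pi\eps t)^{-d/2}\exp\Big(-\lambda t-\frac{x\cdot x}{4\eps t}\Big).
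\]

\noindent\underline{\textit{The disordered coordinates}:}
Fix $\alpha\in(2,3)^{1+d}$ with $1,\alpha_0,\dots,\alpha_d$ rationally independent. The elements of $\mathcal D=\{0,e_0,\dots,e_d,\alpha\}$ are called digits. Let $\mathcal A$ be the set of arrays $a=(a^j_n)_{0\le j\le d,\,n\in\Z}$ of digits, with the uniform product measure $\mathbb P$.

Let $\chi\ge0$ be smooth and $2\pi$-periodic, with integral one over a period and support in $[\pi-b,\pi+b]+2\pi\Z$, where $b\le1$. For $\sigma\in\R^{1+d}$ put $B\sigma=(\sigma_0-\sigma_1,\sigma_1,\dots,\sigma_d)$ and
\begin{equation}\label{Za}
Z_a(\sigma)=B\sigma+\eta\sum_{j=0}^d\int_0^{\sigma_j}H_j(s)\,ds,\qquad H_j(s)=\chi(s)\,a^j_{\lfloor s/2\pi\rfloor}.
\end{equation}
We take $\eta>0$ so small that $\eta':=\eta\|\chi\|_{C^1}$ is small. Then $Z_a$ is a diffeomorphism with derivative $B+O(\eta')$. For $m=(a,y)\in\mathcal A\times\R^{1+d}$ we set
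\[
\bar\sigma(z)=Z_a^{-1}(y+z).
\]

\noindent\underline{\textit{The carrier}:}
Its unknowns are $U=(\zeta,\xi,g,p)$. Here $\zeta\in\mathbb C^{1+d}$, $\xi$ is a complex and $g$ a real symmetric matrix of size $1+d$, and $p=(p_0,\dots,p_d)$ with $p_j\in\R^{1+d}$. Let $\rd:\R^{1+d}\to\R^{1+d}$ be smooth, compactly supported, and equal to each digit on the ball of radius $1/4$ around that digit. Write $\zeta_j=e^{r_j+\ii\sigma_j}$ and define the following functions of $U$. The matrix $V$ has columns $Be_j+\eta\chi(\sigma_j)\rd(p_j)$, and
\begin{gather*}
\kappa=V^{-1}gV^{-T},\qquad
\omega=V^{-1}\Big(e_0+\eps\eta\sum_j\kappa_{jj}\chi'(\sigma_j)\rd(p_j)\Big),\\
\Lambda_j=\eps\kappa_{jj}-r_j+\ii\omega_j,\qquad
\rho_{jl}=\frac1{2\eps}\operatorname{Log}\frac{\xi_{jl}}{\zeta_j\zeta_l}.
\end{gather*}
With $c_j=(\delta_{j0}+4\eps\lambda)^{1/2}$, the equations are
\begin{equation}\label{carrier}
\left\{\begin{aligned}
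\cL\zeta_j&=\Lambda_j\zeta_j,\\
\cL\xi_{jl}&=\big(\Lambda_j+\Lambda_l+2\eps(\kappa_{jl}-\rho_{jl})\big)\xi_{jl},\\
\cL g&=-B(\operatorname{Re}\rho)B^T,\\
\cL p_j&=-\lambda p_j+c_j\chi(\sigma_j)\rd(p_j).
\end{aligned}\right.
\end{equation}
The field $p_j$ stores the digits $a^j$. The entry $\kappa_{jl}$ is an estimate of $\nabla\sigma_j\cdot\nabla\sigma_l$. Its error is measured by $\rho_{jl}$ and corrected through the third equation.

\medskip
\noindent\underline{\textit{The chaotic fields}:}
Let $\phi\ge0$ be smooth on $\R^{1+d}$, with integral one and support in $|z|\le\ell/4$. Let $q:\mathbb C\to\mathbb C$ be smooth with $q(w)=w^2/|w|^2$ for $|w|\ge1/4$. The two complex fields $w_k$, $k\in\Z/2\Z$, solve
\begin{equation}\label{slave}
\cL w_k=-\frac1\eps w_k+\frac{q(w_{k-1})}{\cG_{1/\eps}(\pi e_0)}\sum_{i\in(k+2\Z)\times\Z^d}\phi(B\sigma-\pi i).
\end{equation}
The sum is $2\pi$-periodic in each $\sigma_j$, so it is a function of $\zeta$.

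The solutions $\bar U_m$ of Section \ref{s3} take values in a compact set near which all these formulas are smooth. Outside a neighbourhood of that set we use a cut-off to replace the right-hand side of \eqref{carrier} by $-U$ and the sum in \eqref{slave} by $0$. This gives a dissipative system for $u=(U,w)$, in which the equation for $U$ does not involve $w$.

\medskip
\noindent\underline{\textit{The order of the constants}:}
We first fix a small $\gamma>0$, depending only on $d$, which will bound the coupling between cells. We then choose, in this order, $\eps$ small, $\lambda$ large, $b$ small together with $\chi$, then $\eta$ and $\ell$ small, and finally $\delta$ small. Constants $C_0$ depend only on $d$. Constants $c,C$ may depend on the system, the observables and the bound on $\mathcal V_n'$, but not on $m$.

\section{A Stable Mixing Carrier}\label{s3}

\subsection{Exact Solutions}

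For $m=(a,y)$ define $\bar U_m$ by
\[
\bar\zeta_j=e^{\ii\bar\sigma_j},\qquad\bar\xi_{jl}=\bar\zeta_j\bar\zeta_l,\qquad\bar g=\diag(0,1,\dots,1),\qquad\bar p_j=c_j\,\cG_\lambda*H_j(\bar\sigma_j).
\]

\begin{lemma}\label{exact}
If $|\bar\sigma_j(z)-(2n+1)\pi|\le2b$, then $|\bar p_j(z)-a^j_n|\le1/8$. Moreover, $\bar U_m$ solves \eqref{carrier} on $\R^{1+d}$.
\end{lemma}

\begin{proof}
The image of the measure $c_j\cG_\lambda\,dz$ under $z\mapsto(B^{-1}z)_j$ is $c_j$ times the decaying fundamental solution of $-\eps\partial_s^2+\delta_{j0}\partial_s+\lambda$. Its density is therefore
\[
P_j(s)=\exp\big((\delta_{j0}s-c_j|s|)/2\eps\big).
\]
Since $\bar\sigma(z-z')=\bar\sigma(z)-B^{-1}z'+O(\eta'|z'|)$, the difference $\bar p_j-(P_j*H_j)(\bar\sigma_j)$ tends to zero uniformly as $\eta\to0$.

Let $|s-(2n+1)\pi|\le2b$. For large $\lambda$, the bumps of $H_j$ other than the $n$-th contribute at most $1/24$ to $P_j*H_j(s)$, for any $b\le1$. Since $P_j(0)=1$, for small $b$ the $n$-th bump contributes $a_n^j$ up to $1/24$. Taking $\eta$ small proves the first claim.

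It follows that $\chi(\bar\sigma_j)\rd(\bar p_j)=H_j(\bar\sigma_j)$ and $\chi'(\bar\sigma_j)\rd(\bar p_j)=H_j'(\bar\sigma_j)$. Hence the equation for $p_j$ holds, and $V=DZ_a(\bar\sigma)$. Differentiating $Z_a(\bar\sigma)=y+z$ gives $\kappa_{jl}=\nabla\bar\sigma_j\cdot\nabla\bar\sigma_l$ and then $\cL\bar\sigma=\omega$. Together with $r=0$ and $\rho=0$, these identities give the first three equations.
\end{proof}

\subsection{Mixing of the Translation Action}

For $n\in\Z^{1+d}$ let $\mathsf S^n$ shift each sequence $a^j$ by $n_j$. Then
$Z_a(\sigma+2\pi n)=Z_a(2\pi n)+Z_{\mathsf S^na}(\sigma)$. Thus the maps
\[
(a,y)\mapsto\big(\mathsf S^na,\,y-Z_a(2\pi n)\big)
\]
form an action of $\Z^{1+d}$ that preserves $\mathbb P\otimes dy$ and leaves $\bar U_m$ unchanged. Let $\Omega$ be the quotient. Let $\nu$ be the normalized restriction of $\mathbb P\otimes dy$ to the fundamental domain $\{y\in Z_a([0,2\pi)^{1+d})\}$. The maps $T_z(a,y)=(a,y+z)$ preserve $\nu$, and $\bar U_{T_zm}=T_z\bar U_m$.

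\begin{prop}\label{mix}
Every function of mean zero in $L^2(\nu)$ has an absolutely continuous spectral measure.
\end{prop}

\begin{proof}
An invariant function lifts to a function of $a$ alone that is invariant under all $\mathsf S^n$, so it is constant. It therefore suffices to prove absolute continuity on $\R^{1+d}\setminus\{0\}$ for a set of functions with dense span. We use
\[
F(a,y)=\sum_n\beta(\mathsf S^na)\,h\big(y-Z_a(2\pi n)\big),
\]
where $h\in C_c^\infty$ and $\beta$ depends on finitely many digits, both real. Unfolding the quotient gives
\begin{align*}
\int F(T_zm)F(m)\,d\nu
&=c\sum_n\int\beta(\mathsf S^na)\beta(a)\int h\big(y+z-Z_a(2\pi n)\big)h(y)\,dy\,d\mathbb P\\
&=c'\sum_n\int e^{\ii k\cdot z}\,|\hat h(k)|^2\,I_n(k)\,dk,
\end{align*}
where $I_n(k)=\int\beta(\mathsf S^na)\beta(a)e^{-\ii k\cdot Z_a(2\pi n)}\,d\mathbb P$. The series converges boundedly in $z$, hence in the sense of tempered distributions.

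By \eqref{Za}, $Z_a(2\pi n)-2\pi Bn$ is $\eta$ times a signed sum of $|n|_1=\sum_j|n_j|$ independent digits. At most $C$ of them enter $\beta(\mathsf S^na)\beta(a)$. Consequently
\[
|I_n(k)|\le C\varrho(k)^{(|n|_1-C)_+},\qquad\varrho(k)=\Big|\frac1{|\mathcal D|}\sum_{e\in\mathcal D}e^{\ii\eta k\cdot e}\Big| .
\]
If $\varrho(k)=1$, then $\eta k\in2\pi\Z^{1+d}$ and $\eta k\cdot\alpha\in2\pi\Z$, which forces $k=0$. So $\sum_nI_n$ converges locally uniformly away from $0$, and the spectral measure of $F$ has a continuous density there.
\end{proof}

By the Riemann--Lebesgue lemma, the action on $(\Omega,\nu)$ is mixing. In particular the flow $T_{(t,0)}$ is ergodic.

\subsection{Stability and Asymptotic Phase}

\begin{prop}\label{stab}
Let $U$ solve the carrier equation for $t\ge0$, and let $\delta=\|U(0)-\bar U_m(0)\|_\infty$ be sufficiently small. Then $\|U(t)-\bar U_m(t)\|_\infty\le C\delta$ for all $t\ge0$. Moreover, there is $\psi:[1,\infty)\times\R^d\to\R^{1+d}$ with $|\psi|\le C\delta$ such that
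\begin{gather}
\sup_x|U(z)-\bar U_m(z+\psi(z))|\to0\quad\text{as }t\to\infty,\label{phase}\\
|\psi(z')-\psi(z)|\le C\Big(\frac{t'-t}t+\frac{1+|x'-x|}{\sqrt t}\Big)\quad\text{for }t'\ge t\ge2.\label{slow}
\end{gather}
\end{prop}

The proof is given in Section \ref{s61}.

\section{Reduction to a Spin System}\label{s4}

\subsection{The Interaction between Cells}

Fix $m$. In this section $i,j,l$ are sites of $\Z\times\Z^d$. For $i=(k,n)$ we write $i^\pm=(k\pm1,n)$. Define $z_i=(t_i,x_i)$ by $B\bar\sigma(z_i)=\pi i$, so that
\begin{equation}\label{grid}
|z_i-z_j-\pi(i-j)|\le C_0\eta'|i-j| .
\end{equation}
Let $Q_i=\{|z-z_i|\le\ell\}$, and let $z_i^*=z_i-\ell e_0$ be the centre of its bottom face. We write $\ee(\theta)=e^{2\pi\ii\theta}$ and $K=\cG_{1/\eps}/\cG_{1/\eps}(\pi e_0)$.

A \emph{configuration} for $m$ consists of the following data.
\begin{itemize}
\item Functions $0\le\varphi_i\le\|\phi\|_\infty$, supported in $Q_i$, with $\frac12\le\int\varphi_i\le2$.
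\item A time $t_0$ and integers $k_0(n)$ with $t_0-10\le t_{(k_0(n),n)}\le t_0-\ell$.
\item A solution $v=(v_0,v_1)$ of $\cL v=-v/\eps$ for $t>t_0$ with $|v|\le\gamma$, extended by zero to $t\le t_0$.
\end{itemize}
Given a configuration and $\vartheta\in\mathbb T^{\Z^d}$, we consider
\begin{equation}\label{w}
w_k=v_k+\sum_{j\in(k+2\Z)\times\Z^d}K*(\varphi_jh_j),
\end{equation}
where on $Q_{(k,n)}$
\begin{equation}\label{h}
h_{(k,n)}=\begin{cases}q(w_{k-1}),&t>t_0,\\ \ee(2^{k-k_0(n)+1}\vartheta_n),&t\le t_0,\ k\ge k_0(n),\\1,&t\le t_0,\ k<k_0(n).\end{cases}
\end{equation}
For $t>t_0$ this is a Cauchy problem with Lipschitz nonlinearity, so it has a unique bounded solution. If $\sigma$ is uniformly close to $\bar\sigma$, the functions $\varphi_i=\phi(B\sigma-\pi i)$ are allowed in a configuration, and the equation is \eqref{slave}. We also allow $t_0=-\infty$ and $v=0$, in which case \eqref{w}--\eqref{h} describes the bounded entire solutions.

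The \emph{standard configuration} has $\varphi_i=\phi(B\bar\sigma-\pi i)$ and $v=0$, and $k_0(n)$ is the largest $k$ with $t_{(k,n)}\le t_0-1$. Using it with $t_0=0$, we define
\[
\Gamma_m(\vartheta)=(\bar U_m(0),w(0)).
\]
By \eqref{w}--\eqref{h}, this has the form stated in Theorem \ref{thm2}.

For $z\in Q_i$ and $z'\in Q_j$, put $K_{ij}(z,z')=K(z-z')-\delta_{j,i^-}$ if the first coordinate of $i-j$ is odd, and $K_{ij}=0$ otherwise. For $i=(k,n)$ and $z\in Q_i$, equation \eqref{w} reads
\begin{equation}\label{read}
w_{k-1}(z)=\int\varphi_{i^-}h_{i^-}+\mathcal E_i(z),\qquad
\mathcal E_i(z)=v_{k-1}(z)+\sum_j\int K_{ij}(z,z')\varphi_j(z')h_j(z')\,dz' .
\end{equation}

\begin{lemma}\label{kernel}
If $\eps$ is small, and then $\eta$ and $\ell$ are small, we have $\sup_i\sum_je^{2|i-j|}\|K_{ij}\|_\infty\le\gamma$.
\end{lemma}

\begin{proof}
For $t>0$ we have $K(t,x)=(\pi/t)^{d/2}e^{-(I-\pi)/\eps}$, where $I=t+x\cdot x/4t\ge|(t,x)|$. By \eqref{grid} we may assume that $(t,x)=z-z'$ is within $|i-j|/100$ of $\pi(i-j)$.

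Let $j\ne i^-$ and $K_{ij}(z,z')\neq0$. If $|i-j|\ge2$, then $I-\pi\ge|i-j|/2$. If $|i-j|=1$, then $i-j=(1,n)$ with $n\ne0$, and $I-\pi\ge1/2$. Moreover, $t\le1$ implies $|x|\ge3$ and hence $1/t\le I$. Therefore
\[
|K_{ij}|\le C_0I^{d/2}e^{-(I-\pi)/\eps}\le C_0e^{-|i-j|/4\eps}.
\]
These terms contribute at most $\gamma/2$ when $\eps$ is small. Since $K(\pi e_0)=1$, the term $j=i^-$ tends to zero as $\eta,\ell\to0$.
\end{proof}

\subsection{Lyapunov--Perron Reduction}

For a map $F=(F_i)$ of variables $X=(X_j)$ attached to the sites, put
\[
[F]_1=\sup_i\sum_je^{2|i-j|}\|D_jF_i\|_\infty,\qquad
[F]_2=\sup_i\sum_{j,l}e^{|i-j|+|i-l|}\|D_jD_lF_i\|_\infty .
\]
The chain rule gives
\begin{equation}\label{chain}
[F\circ G]_1\le[F]_1[G]_1,\qquad[F\circ G]_2\le[F]_1[G]_2+[F]_2[G]_1^2 .
\end{equation}
We attach an angle $\theta_j\in\R$ to each site and write $\Theta=(\theta_j)$. In order to compare configurations, we also treat their data as variables:
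\[
X_j=\big(\theta_j,\ \varphi_j,\ \iota_j,\ \gamma^{-1}v|_{Q_j}\big),\qquad\iota_j=\mathbf 1_{t>t_0}|_{Q_j}.
\]
The last three entries carry the supremum norm. They range over the convex set given by the conditions on $\varphi_j$ above, $0\le\iota_j\le1$ and $|v|\le\gamma$.

\begin{prop}\label{red}
There are real functions $A_i(\Theta)$ and fields $w[\Theta]$, which are $1$-periodic in each angle and continuous in the product topology, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item As functions of $X$ they satisfy $\sup_i|A_i|+[A]_1+[A]_2\le C_0\gamma$. For two configurations,
\begin{equation}\label{wlip}
|w[\Theta](z)-w'[\Theta'](z)|\le|v(z)-v'(z)|+C\sum_je^{-c|z-z_j|}\|X_j-X_j'\| .
\end{equation}
\item $A_i$ depends only on the $\theta_j$ with $t_j<t_i$, and $w[\Theta](z)$ only on those with $t_j-\ell<t$.
\item Suppose that $\theta_{(k,n)}=0$ for $k<k_0(n)$, that $\theta_{(k_0(n),n)}=\vartheta_n$, and that
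\begin{equation}\label{cml}
\theta_i=2\theta_{i^-}+A_i(\Theta)\pmod1
\end{equation}
at all other sites with $t_i-\ell<T$. Then $w[\Theta]$ solves \eqref{w}--\eqref{h} up to time $T$. At such a site $i=(k,n)$, if $t_i-\ell>t_0$, the number $w_{k-1}(z_i^*)$ has modulus at least $1/4$ and argument $2\pi\theta_i$. For $t_0=-\infty$ only \eqref{cml} is required.
\end{enumerate}
\end{prop}

\begin{proof}
We look for $h_j=\ee(2\theta_j+2\beta_j)$, where $\beta_j$ is a real function on $Q_j$ with $|\beta_j|\le1/100$. With $\mathcal E_i$ as in \eqref{read}, put
\[
Y_i=\int\varphi_{i^-}\ee(2\beta_{i^-}),\qquad
b_i(z)=\frac{\iota_i(z)}{2\pi}\Arg\Big(1+\frac{\ee(-2\theta_{i^-})\,\mathcal E_i(z)}{Y_i}\Big).
\]
We have $\operatorname{Re}Y_i\ge0.49$ and $|\mathcal E_i|\le3\gamma$. Consider the fixed point equation
\begin{equation}\label{fp}
\beta_i=\mathcal B_i(X,\beta):=b_i-b_i(z_i^*).
\end{equation}
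Every term of $\mathcal B$ and of its first two derivatives contains a factor $K_{ij}$ or $\gamma$. By Lemma \ref{kernel}, $|\mathcal B|+[\mathcal B]_1+[\mathcal B]_2\le C_0\gamma$. So $\mathcal B$ is a smooth uniform contraction in $\beta$. Its iterates $\beta^{(r)}$, starting from $0$, converge together with their first two derivatives. By \eqref{chain},
\[
[\beta^{(r+1)}]_1\le C_0\gamma(1+[\beta^{(r)}]_1),\qquad
[\beta^{(r+1)}]_2\le C_0\gamma\big([\beta^{(r)}]_2+(1+[\beta^{(r)}]_1)^2\big).
\]
Hence the fixed point satisfies $|\beta|+[\beta]_1+[\beta]_2\le C_0\gamma$. Define $w[\Theta]$ by \eqref{w}, and set
\[
A_i=\frac1{2\pi}\Arg Y_i+b_i(z_i^*).
\]
Since $\Arg Y_i$ vanishes identically when $\beta=0$, the bounds on $A$ follow. The exponential decay of $K$ gives \eqref{wlip}. Periodicity and continuity pass from the iterates to their uniform limit.

Because $K=0$ for $t\le0$, induction on $r$ shows that $\beta_i(z)$ and $b_i(z)$ depend only on the $\theta_j$ with $t_j-\ell<t$. This proves (b).

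For (c), note that $\beta=0$ for $t\le t_0$ and that $A_i=0$ if $t_i-\ell\le t_0$. Hence \eqref{h} holds for $t\le t_0$. For $z\in Q_i$ with $t_0<t<T$, formula \eqref{read} shows that $|w_{k-1}(z)|\ge1/4$ and
\[
\frac1{2\pi}\arg w_{k-1}(z)=2\theta_{i^-}+\frac1{2\pi}\Arg Y_i+b_i(z)=\theta_i+\beta_i(z)\pmod1 .
\]
Thus $h_i=q(w_{k-1})$.
\end{proof}

\subsection{Gibbs Representation}

Fix $L\in\mathbb N$ and $T>t_0+10$. Let $k_1(n)$ be the largest $k$ with $t_{(k,n)}-\ell<T$, and put
\[
S=\{(k,n):\ |n|\le L,\ k_0(n)\le k\le k_1(n)\}.
\]
The sites with $k=k_0(n)$ form the \emph{bottom} of $S$, and those with $k=k_1(n)$ form its \emph{top}. Let $S^\circ$ be $S$ without its top.

The \emph{truncated orbit} has $\theta=0$ outside $S$, equals $\vartheta$ on the bottom, and solves \eqref{cml} on the rest of $S$. By Proposition \ref{red}(b) it is determined recursively. Any limit point of the truncated orbits as $L\to\infty$ satisfies the hypotheses of Proposition \ref{red}(c). By uniqueness, the corresponding fields converge to $w$, locally uniformly for $t\le T$.

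We describe truncated orbits by spins, with $s_i\in\{0,1\}$ on $S^\circ$ and $s_i\in[0,1]$ on the top. Given $s$, consider the equations for real numbers
\begin{equation}\label{code}
\theta_i=s_i\ \text{ on the top},\qquad2\theta_i=s_i+\theta_{i^+}-A_{i^+}(\Theta)\ \text{ on }S^\circ,\qquad\theta_i=0\ \text{ outside }S .
\end{equation}
They define a contraction. This remains so in the submultiplicative matrix norm
\begin{equation}\label{norm}
\|M\|=\sup_i\sum_je^{|i-j|/2}\|M_{ij}\|_\infty,
\end{equation}
because $e^{1/2}/2+C_0\gamma<0.9$. So there is a unique solution $\Theta(s)$, its entries lie in $[-C_0\gamma,1+C_0\gamma]$, and
\begin{equation}\label{codelip}
|\theta_i(s)-\theta_i(s')|\le C_0\sum_je^{-|i-j|/2}|s_j-s_j'| .
\end{equation}
We write $\osc_j$ for the largest change of a function when only $s_j$ is changed.

\begin{lemma}\label{gibbs}
There are functions $\cH_i(s)$, $i\in S^\circ$, with $\osc_j\cH_i\le C_0\gamma e^{-|i-j|/2}$ and the following property. If $\vartheta$ has a regular law, the truncated orbit has the law of $\Theta(s)$ modulo $1$, where the density of $s$ with respect to the uniform measure is proportional to
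\begin{equation}\label{dens}
\exp\Big(-\sum_{i\in S^\circ}\cH_i(s)-\sum_{|n|\le L}\mathcal V_n\big(\theta_{(k_0(n),n)}(s)\big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau$ denote the top angles. Put $\mathcal C_i=2\theta_i-\theta_{i^+}+A_{i^+}(\Theta)$ for $i\in S^\circ$, and let $\mathcal N$ be the matrix $(2\delta_{ij}-\delta_{i^+j})_{i,j\in S^\circ}$. The orbits ending at a given $\tau$ are the solutions of $\mathcal C\in\Z^{S^\circ}$, taken modulo integer vectors. Each integer value of $\mathcal C$ gives exactly one real solution. Adding an integer vector $n$ to $\theta|_{S^\circ}$ adds $\mathcal Nn$ to $\mathcal C$. By binary expansion in each column, $\{0,1\}^{S^\circ}$ is a complete set of residues modulo $\mathcal N\Z^{S^\circ}$. Hence \eqref{code} lists each orbit ending at $\tau$ exactly once.

Order the sites by $t_i$. By Proposition \ref{red}(b), the derivative of $\mathcal C$ with respect to the angles off the bottom is triangular with diagonal $-1$. Its derivative with respect to $\theta|_{S^\circ}$ is $\mathcal N(I+\mathcal M)$, where
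\[
\mathcal M=\mathcal N^{-1}(\partial_{\theta_j}A_{i^+})_{i,j\in S^\circ},\qquad\|\mathcal N^{-1}\|\le3,\qquad\|\mathcal M\|\le C_0\gamma .
\]
Comparing the coordinates $(\mathcal C,\vartheta)$ and $(\mathcal C,\tau)$, we obtain
\begin{equation}\label{H}
\Big|\det\frac{\partial\tau}{\partial\vartheta}\Big|=2^{|S^\circ|}\exp\sum_i\cH_i,\qquad\cH_i=\sum_{r\ge1}\frac{(-1)^{r-1}}r(\mathcal M^r)_{ii}.
\end{equation}
The change of variables formula now gives \eqref{dens}. Differentiating the series and using $[A]_2\le C_0\gamma$ yields $\sum_le^{|i-l|/2}\|\partial_{\theta_l}\cH_i\|_\infty\le C_0\gamma$. Together with \eqref{codelip}, this bounds $\osc_j\cH_i$.
\end{proof}

\subsection{Loss of Memory}

In the next statement, observables are evaluated at $(U,w)$ for an arbitrary fixed function $U$. The constants do not depend on $U$.

\begin{prop}\label{memory}
Let $\Phi,\Psi$ be local observables, and let all initial angles have regular laws.
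\begin{enumerate}[label=\textup{(\alph*)}]
\item Consider two configurations for the same $m$. Suppose that both start no later than $t-2R$, and that $\|\varphi_i-\varphi_i'\|_\infty\le\varsigma\le1$ whenever $|z_i-z|\le R$. Then
\[
|\E\Phi_z(U,w)-\E\Phi_z(U,w')|\le C(\sqrt\varsigma+e^{-cR}).
\]
\item For every configuration, $|\Cov(\Phi_z,\Psi_{z'})|\le Ce^{-c\min(|z-z'|,\,t-t_0)}$.
\end{enumerate}
\end{prop}

The proof is given in Section \ref{s62}.

\section{Proofs of the Main Results}\label{s5}

\subsection{Construction of the Measure}

Take the standard configuration with uniform $\vartheta$. The functions $(\bar U_m,w)$ are bounded and equicontinuous, uniformly in $t_0$. By Proposition \ref{memory}(a), their laws converge as $t_0\to-\infty$ to a measure $\mu_m$, which is carried by $\cX$. The construction is measurable in $m$ and commutes with translations, so $T_z$ maps $\mu_m$ to $\mu_{T_zm}$. Thus
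\[
\mu=\int_\Omega\mu_m\,d\nu(m)
\]
is invariant. For a local observable put $\bar\Phi(m)=\int\Phi\,d\mu_m$. The elements of $\cX$ are uniformly Lipschitz, so $z\mapsto\bar\Phi(T_zm)$ is Lipschitz, uniformly in $m$.

For the standard configuration and any regular law, Proposition \ref{memory} gives
\begin{equation}\label{conv}
|\E\Phi_z-\bar\Phi(T_zm)|\le Ce^{-c(t-t_0)},\qquad|\Cov_{\mu_m}(\Phi_z,\Phi)|\le Ce^{-c|z|}.
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}

\emph{The SRB property.} Fix $m$ and take $T=0$. With $t_0=-\infty$ and $L=\infty$, equations \eqref{code} still have a unique bounded solution, and \eqref{codelip} holds. This is true for arbitrary bounded real top values $\tau$. By Proposition \ref{red}(c), $(\bar U_m,w[\Theta(s)])$ is a solution for $t\le0$. It continues uniquely to an element of $\cX$.

Fix the binary spins and call this element $u^\tau$. We claim that $(u^\tau)$ is an unstable plaque. Property (P1) follows from \eqref{codelip} and \eqref{wlip}. Property (P2) holds because $2\pi\tau_n$ is the argument of $w_{k-1}(z_i^*)$ at the top site $i=(k,n)$.

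Let $u=(U,w')$ be as in (P3). Proposition \ref{stab}, applied from initial times tending to $-\infty$, gives $U=\bar U_m$. On $Q_i\cap\{t\le0\}$, let $\theta_i'+\beta_i'$ be the value of $(2\pi)^{-1}\arg w'_{k-1}$ close to $\theta_i+\beta_i$, normalized by $\beta_i'(z_i^*)=0$. By \eqref{read}, $\beta'$ solves \eqref{fp} for $t\le0$. The restriction of \eqref{fp} to $t\le0$ is a closed equation and a contraction. Hence $w'=w[\Theta']$ for $t\le0$, and $\Theta'$ satisfies \eqref{cml}. The integers $2\theta_i'-\theta'_{i^+}+A_{i^+}(\Theta')$ are close to $s_i$, so they equal $s_i$. Thus $u=u^{\tau'}$ for some $\tau'$, which proves (P3).

Now take the standard configuration with uniform $\vartheta$. Let $t_0\to-\infty$, and let $L\to\infty$ fast enough that the laws of the truncated solutions converge to $\mu_m$ on $\{t\le0\}$. Let $\mathbf P_m$ be a weak limit point of the laws of the spins, chosen measurably in $m$. By Proposition \ref{red}(a) and the contraction in the norm \eqref{norm}, the maps $s\mapsto w[\Theta(s)]$ converge to the map just considered, uniformly in $s$ and locally uniformly in $z$. So $\mu_m$ is the image of $\mathbf P_m$.

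By Lemma \ref{gibbs}, changing the spins in a finite set $W$ changes $\sum_i\cH_i$ by at most $C_0\gamma|W|\le|W|\log2$. Hence the conditional density of these spins, given all others and taken with respect to the uniform measure, satisfies
\begin{equation}\label{finite}
2^{-|W|}\le\text{conditional density}\le2^{|W|}.
\end{equation}
These bounds can be written as inequalities between integrals of nonnegative continuous functions. They therefore hold for $\mathbf P_m$. Conditioning on $m$ and on the binary spins gives the mixture required in Definition \ref{def:srb}.

\medskip
\emph{Mixing.} For a local observable,
\[
\Cov_\mu(\Phi_z,\Phi)=\Cov_\nu(\bar\Phi\circ T_z,\bar\Phi)+\int\Cov_{\mu_m}(\Phi_z,\Phi)\,d\nu(m).
\]
By Proposition \ref{mix}, the first term on the right is the Fourier transform of an absolutely continuous measure. The second is the Fourier transform of a finite signed measure. It is integrable by \eqref{conv}, so that measure is absolutely continuous too. Local observables are dense in $L^2(\mu)$, and the functions with absolutely continuous spectral measure form a closed subspace. This proves (ii).

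\medskip
\emph{Entropy.} The points $z_i$ are those where $\zeta\in\{\pm1\}^{1+d}$, and there $\zeta_0\zeta_1=(-1)^k$. They can thus be read off from $u$, together with the parity of $k$. Let $z_i$ be the one nearest to the origin, with ties broken lexicographically. Partition $\cX$, up to a null set, according to whether $(2\pi)^{-1}\arg w_{k-1}(z_i^*)$ lies in $[0,\frac12)$ or in $[\frac12,1)$.

Consider an atom of the join of $M$ translates of this partition by points of $20\Z^{1+d}$. By invariance we may assume that it refers to times $t\le-40$. For fixed $m$ it prescribes a half circle for $\theta_i$ at $M$ sites with mutual distances at least $3$. By \eqref{code},
\[
\theta_i\in\tfrac12s_i+\tfrac14s_{i^+}+\tfrac18s_{i^{++}}+\big[-C_0\gamma,\tfrac18+C_0\gamma\big].
\]
Each half circle therefore excludes one of the triples $(0,0,1)$ and $(1,0,1)$. By \eqref{finite}, each triple has conditional probability at least $1/64$. So the atom has measure at most $(63/64)^M$ for every $\mu_m$, and hence for $\mu$. The entropy of the action of $20\Z^{1+d}$ is at least $\log(64/63)$. \qed

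\subsection{Proof of Theorem \ref{thm2}}

Part (ii) follows from \eqref{conv} and the mixing of $\nu$.

For (i), apply Birkhoff's theorem to $\bar\Phi\circ T_y$, for rational $y$ and for $\Phi$ in a countable set that is dense in $C(\cX)$. By density and the Lipschitz bound, $\nu$-a.e.\ $m$ satisfies
\begin{equation}\label{birk}
\frac1T\int_0^T\bar\Phi(T_{(t,0)+y}m)\,dt\to\int\Phi\,d\mu
\end{equation}
for all local observables, uniformly for bounded $y$. Fix such an $m$.

Let $u=(U,w)$ start from $\Gamma_m(\vartheta)+v$. The carrier $U$ does not depend on $\vartheta$, and Proposition \ref{stab} applies to it. Extend $U$ by $\bar U_m$ to $t<0$. For small $\delta$, the field $w$ comes from a configuration for $m$ with $t_0=0$ and $\varphi_i=\phi(B\sigma-\pi i)$.

Put $m_t=T_{\psi(t,0)}m$. Since $|\psi|\le C\delta$, the standard configuration for $m_t$ is also a configuration for $m$. By \eqref{phase} and \eqref{slow}, $U-\bar U_{m_t}$ tends to zero on a ball of any fixed radius around $(t,0)$. Apply Proposition \ref{memory}(a) and \eqref{conv}, letting first $t\to\infty$ and then $R\to\infty$. This gives
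\[
\E\Phi_{(t,0)}(u)-\bar\Phi\big(T_{(t,0)+\psi(t,0)}m\big)\to0 .
\]
Fix $h>0$. On $[T,(1+h)T]$ the function $\psi(t,0)$ varies by at most $Ch+o(1)$, by \eqref{slow}. By \eqref{birk}, the average of $\E\Phi_{(t,0)}$ over this interval is within $Ch+o(1)$ of $\int\Phi\,d\mu$. Dividing $[r,T]$ into such intervals and letting $h\to0$, we find that the expected time averages converge to $\int\Phi\,d\mu$.

By Proposition \ref{memory}(b), the time average up to $T$ has variance $O(1/T)$. The Borel--Cantelli lemma gives almost sure convergence along $T=n^2$. Since $\Phi$ is bounded, convergence follows for all $T\to\infty$. \qed

\section{Technical Results}\label{s6}

\subsection{Proof of Proposition \ref{stab}}\label{s61}

Gronwall's inequality and parabolic smoothing give $|U-\bar U_m|\le C\delta$ for $0\le t\le1$, and $\|U(1)-\bar U_m(1)\|_{C^2}\le C\delta$. By dissipativity, each derivative of $U$ is bounded for $t\ge1$, uniformly in $m$ and $\delta$.

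As long as $|U-\bar U_m|\le\delta_1$, for a small fixed $\delta_1$, the cut-off is inactive and we can choose the real phases $\sigma$ close to $\bar\sigma$. By Lemma \ref{exact} the digits are then read without error:
\[
\chi(\sigma_j)\rd(p_j)=H_j(\sigma_j),\qquad\chi'(\sigma_j)\rd(p_j)=H_j'(\sigma_j),\qquad V=DZ_a(\sigma).
\]
Put $Z=Z_a(\sigma)$ and $\psi=Z-y-z$, so that $\sigma(z)=\bar\sigma(z+\psi(z))$. With $\nabla Z$ the spatial Jacobian matrix, define
\[
E=B^{-1}(g-\nabla Z\,\nabla Z^T)B^{-T},\qquad Y=(r/\eps,\rho,E),\qquad\|Y\|_*=\|Y\|_\infty+\sqrt\eps\,\|\nabla(r/\eps,\rho)\|_\infty .
\]
We work on an interval $[1,T]$ on which
\begin{equation}\label{boot}
|U-\bar U_m|\le\delta_1,\qquad\|\psi(t)\|_{C^2}\le1,\qquad M:=\sup_{1\le t\le T}t^{3/2}\|Y(t)\|_*\le\delta_1 .
\end{equation}
In particular $|\nabla\sigma|\le C_0$.

\medskip
\emph{Step 1: the equations for $\psi$ and $Y$.}
Let $\Sigma_{jl}=\nabla\sigma_j\cdot\nabla\sigma_l$. Since $\nabla Z=V\nabla\sigma$,
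\[
\kappa-\Sigma=(V^{-1}B)E(V^{-1}B)^T=E+O(\eta'|E|).
\]
Write $\zeta_j=e^{n_j}$ with $n_j=r_j+\ii\sigma_j$, and $\xi_{jl}=e^{n_j+n_l+2\eps\rho_{jl}}$. Using $\cL e^n=(\cL n-\eps\nabla n\cdot\nabla n)e^n$ in \eqref{carrier}, we obtain
\begin{align*}
\cL\sigma_j&=\omega_j+2\eps\nabla r_j\cdot\nabla\sigma_j,\\
\cL r_j&=-r_j+\eps(\kappa-\Sigma)_{jj}+\eps\nabla r_j\cdot\nabla r_j,\\
\cL\rho_{jl}&=-\rho_{jl}+\kappa_{jl}+\nabla n_j\cdot\nabla n_l+2\eps\nabla\rho_{jl}\cdot(\nabla n_j+\nabla n_l+\eps\nabla\rho_{jl}).
\end{align*}
Here $\nabla n_j\cdot\nabla n_l=-\Sigma_{jl}+O(|\nabla r|)$. The first equation and the definition of $\omega$ give
\begin{equation}\label{heat}
\cL\psi=F:=\eps\sum_j\Big(\eta(\kappa-\Sigma)_{jj}H_j'(\sigma_j)+2(\nabla r_j\cdot\nabla\sigma_j)Ve_j\Big),\qquad|F|\le C_0\eps\|Y\|_* .
\end{equation}
With $k,k'$ running over the spatial directions, it follows that
\[
\cL(\nabla Z\,\nabla Z^T)=\sum_k\partial_k\big(F\otimes\partial_kZ+\partial_kZ\otimes F\big)-F\otimes\Delta\psi-\Delta\psi\otimes F-2\eps\sum_{k,k'}\partial_{kk'}\psi\otimes\partial_{kk'}\psi .
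\]
Collecting these identities, we have
\[
\cL Y=JY+N_0+\operatorname{div}N_1+N_2,\qquad J(\tilde r,\rho,E)=\big(-\tilde r+(E_{jj})_j,\ -\rho+E,\ -\operatorname{Re}\rho\big).
\]
The terms $N_1$ and $N_2$ occur only in the equation for $E$, and
\[
|N_0|\le C_0(\eta'+\sqrt\eps)\|Y\|_*,\qquad|N_1|\le C_0\eps\|Y\|_*,\qquad|N_2|\le C_0|\nabla^2\psi|^2 .
\]

\medskip
\emph{Step 2: the fast variables.}
The real linear map $J$ is semisimple, with eigenvalues $-1$ and $(-1\pm\ii\sqrt3)/2$. Thus $|e^{tJ}|\le C_0e^{-t/2}$. Also $\nabla e^{\eps t\Delta}$ has norm at most $C_0(\eps t)^{-1/2}$ on $L^\infty$. Duhamel's formula gives
\[
M_0:=\sup t^{3/2}\|Y\|_\infty\le C\delta+C_0(\eta'+\sqrt\eps)M+C\sup t^{3/2}\|\nabla^2\psi\|_\infty^2 .
\]
Next apply Duhamel's formula for $\cL+1$ to the components $r/\eps$ and $\rho$, and differentiate it. This gives
\[
M\le C\delta+C_0M_0+C_0(\eta'+\sqrt\eps)M .
\]
Since $\eps$ and $\eta'$ are small, we conclude that
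\begin{equation}\label{M}
M\le C\delta+C\sup t^{3/2}\|\nabla^2\psi\|_\infty^2 .
\end{equation}

\medskip
\emph{Step 3: the slow variable.}
We have $\|F(t)\|_\infty\le CMt^{-3/2}$. As $F$ is bounded in $C^3$, interpolation gives
\[
\|\nabla F(t)\|_\infty\le C\|F(t)\|_\infty^{2/3}\le CM^{2/3}t^{-1}.
\]
By \eqref{heat},
\[
\|\nabla^2\psi(t)\|_\infty\le\frac{C\delta}t+C\int_1^t\min\Big\{\frac{Ms^{-3/2}}{t-s},\frac{M^{2/3}s^{-1}}{(t-s)^{1/2}}\Big\}ds\le\frac{C(\delta+M^{2/3})}t .
\]
Here we use the second bound for $t-s\le1$ and the first otherwise. Now \eqref{M} yields $M\le C\delta+CM^{4/3}$. If $\delta_1$ is small, then $M\le C\delta$. Using \eqref{heat} again,
\[
|\psi|\le C\delta,\qquad|\nabla\psi|\le C\delta t^{-1/2},\qquad|\nabla^2\psi|\le C\delta^{2/3}.
\]
So $\zeta$, $\xi$ and $g$ differ from the corresponding components of $\bar U_m(z+\psi(z))$ by at most $C\delta t^{-1/2}$. The linear equation $(\cL+\lambda)p_j=c_jH_j(\sigma_j)$ gives $|p_j-\bar p_j|\le C\delta$. Hence $|U-\bar U_m|\le C\delta$. For small $\delta$ all inequalities in \eqref{boot} are strict, so they hold for all $T$.

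\medskip
\emph{Step 4: the asymptotic phase.}
For $t'\ge t\ge2$, equation \eqref{heat} gives
\[
\psi(t')=e^{\eps(t'-t/2)\Delta}\psi(t/2)+O(t^{-1/2}).
\]
The first term has time derivative $O(1/t)$ and gradient $O(t^{-1/2})$. This proves \eqref{slow}. Finally, as $t\to\infty$ and uniformly in $x$,
\[
p_j(z)=c_j\int_{0<t'<t/2}\cG_\lambda(z')\,H_j\big(\bar\sigma_j(z-z'+\psi(z-z'))\big)\,dz'+o(1).
\]
By \eqref{slow} and dominated convergence we may replace $\psi(z-z')$ by $\psi(z)$. Thus $p_j(z)=\bar p_j(z+\psi(z))+o(1)$, which completes the proof of \eqref{phase}. \qed

\subsection{Proof of Proposition \ref{memory}}\label{s62}

We use Dobrushin's comparison theorem \cite[Theorem 8.20]{Geo} in the following form. Let $\mathbf P,\mathbf P'$ be strictly positive probability measures on $\{0,1\}^W$, with $W$ finite. Let $C_{jl}$ be the largest change, in total variation, of the conditional law of $s_j$ under $\mathbf P$ when $s_l$ is changed. Let $\mathsf b_l$ be the largest total variation distance between the conditional laws of $s_l$ under $\mathbf P$ and $\mathbf P'$. If $\sup_j\sum_lC_{jl}<1$, then
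\begin{equation}\label{dob}
\Big|\int F\,d\mathbf P-\int F\,d\mathbf P'\Big|\le\sum_{j,l}\osc_j(F)\,D_{jl}\,\mathsf b_l,\qquad D=\sum_{r\ge0}(C_{jl})^r .
\end{equation}

We may assume that $R$ is large. Put $W_R=\{i:|z_i-z|\le R\}$. Take $T$ and $L$ so large that $W_R\subset S^\circ$ for both configurations. Fix the spins outside $W_R$ arbitrarily, and separately in the two systems. Let $\mathbf P,\mathbf P'$ be the resulting conditional laws on $W_R$. We show that the two conditional expectations of $\Phi_z$ differ by at most $C(\sqrt\varsigma+e^{-cR})$.

\medskip
\emph{The Dobrushin matrix.}
Attach the term $\mathcal V_n$ in \eqref{dens} to the bottom site $i=(k_0(n),n)$. By \eqref{codelip}, its oscillation in $s_j$ is at most $Ce^{-|i-j|/2}$. For $j\in W_R$ and large $R$ this is at most $\gamma e^{-|i-j|/4}$. By Lemma \ref{gibbs}, every term of the energy attached to a site $i$ therefore has oscillation at most $C_0\gamma e^{-|i-j|/4}$ in $s_j$. A mixed second difference is at most twice either first difference, so
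\[
C_{jl}\le C_0\gamma\sum_i\min\big(e^{-|i-j|/4},e^{-|i-l|/4}\big)\le C_0\gamma e^{-|j-l|/16}.
\]
For small $\gamma$ we obtain $\sup_j\sum_lC_{jl}e^{|j-l|/20}\le1/2$. Hence $D_{jl}\le2e^{-|j-l|/20}$.

\medskip
\emph{Comparison of the two systems.}
Write $\varsigma'=\varsigma+e^{-cR}$, where $c>0$ may decrease from line to line. On $W_R$ we have $\iota_j=\iota_j'=1$, and $v,v'$ are $O(e^{-cR})$. So the data of the two configurations differ by at most $C\varsigma'$ on $W_R$, and by at most $C$ elsewhere.

Give both systems the same spins on $W_R$ and subtract the equations \eqref{code} there. Proposition \ref{red}(a) and the contraction in the norm \eqref{norm} yield $\|X_i-X_i'\|\le C\varsigma'$ on $W_{3R/4}$. By \eqref{wlip}, the two values of $\Phi_z$ differ by at most $C\varsigma'$.

For $i\in W_{R/2}$, expand the matrix products in \eqref{H}. The terms involving a site outside $W_{2R/3}$ sum to $O(e^{-cR})$ in each system. The remaining terms can be compared using the bound on $[A]_2$. This gives $|\cH_i-\cH_i'|\le C\varsigma'$. For $l\in W_{R/4}$ it follows that
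\[
\mathsf b_l\le C\sum_i\min\big(\varsigma',e^{-|i-l|/4}\big)+Ce^{-cR}\le C\sqrt{\varsigma'} .
\]
For the other sites we use $\mathsf b_l\le1$. By \eqref{wlip} and \eqref{codelip},
\begin{equation}\label{oscPhi}
\osc_j\Phi_z\le Ce^{-c|z_j-z|}.
\end{equation}
Inserting these bounds in \eqref{dob} proves the claim. Averaging over the outer spins and letting $L\to\infty$ gives (a).

\medskip
\emph{Correlations.}
Take two copies of the same configuration and $R=\frac12\min(|z-z'|,t-t_0)$. By the claim, the conditional expectation of $\Phi_z$ given the spins outside $W_R$ is within $Ce^{-cR}$ of a constant. By \eqref{oscPhi}, $\Psi_{z'}$ is within $Ce^{-cR}$ of a function of those spins. Hence $|\Cov(\Phi_z,\Psi_{z'})|\le Ce^{-cR}$. Letting $L\to\infty$ gives (b). \qed

\end{document}
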